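\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\OO}{\mathcal O}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fd}{\mathfrak d}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}\newcommand{\half}{\tfrac12}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\trop}{trop}
\newtheorem{theorem}{Theorem}[section]
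\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Subconvexity in the discriminant of the base field]{Shimura curves, fourth moments\\ and subconvexity in the discriminant of the base field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Subconvex bounds for automorphic $L$-functions are usually proved over a fixed number field. We prove one in which the field varies. For three Hilbert newforms of parallel weight two and squarefree level $\fn\neq(1)$ over a totally real field $F\neq\Q$ of given degree, the central value of the triple product $L$-function is $O((D_F^{3/2}\Nm\fn)^{1+\varepsilon})$, whereas convexity gives the exponent $2$ for the discriminant $D_F$. The bound remains true after summing over the third form. We deduce it from a logarithmic bound, uniform in $F$, for the fourth moment of a quaternionic newform. This in turn comes from the arithmetic Hodge index theorem, applied to a line bundle of self-intersection zero on a Shimura curve. As an application, we obtain bounds of Burgess strength for real quadratic and Artin twists of triple products of elliptic curves.
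\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d\geq2$ and discriminant $D_F$. The conductor of an $L$-function of degree $n$ over $F$ is divisible by $D_F^n$, so the convexity bound for its central value contains the factor $D_F^{n/4}$. The subconvexity problem in the discriminant aspect asks for a smaller exponent. The general theorems on subconvexity, such as those of Michel and Venkatesh \cite{MV}, do not address this problem, because their constants depend on $F$. We solve it for triple products of newforms in the following family.

\begin{definition}
For a squarefree ideal $\fn\neq(1)$ of $\OO_F$, let $\cA(\fn)$ be the set of cuspidal representations of $\mathrm{PGL}_2(\A_F)$ generated by holomorphic Hilbert newforms of parallel weight two and level $\fn$. We put $\ell:=\log(D_F\Nm\fn)$.
\end{definition}

All $L$-functions are taken without gamma factors and have their centre at $s=\half$. Our first main result is the following.

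\begin{theorem}\label{thm:main1}
For all $\pi_1,\pi_2\in\cA(\fn)$ we have
\[
 \sum_{\pi_3\in\cA(\fn)}L(\half,\pi_1\times\pi_2\times\pi_3)\ll_d D_F^{3/2}\,\Nm\fn\;\ell^{9d+2},
\]
and every term of the sum is non-negative.
\end{theorem}

The set $\cA(\fn)$ has roughly $D_F^{3/2}\Nm\fn$ elements, so this is the Lindel\"of hypothesis on average. Each $L$-function in the sum has conductor $D_F^8\Nm\fn^5$, and its convexity bound is $(D_F^2\Nm\fn^{5/4})^{1+\varepsilon}$. Keeping one term therefore gives a bound that is subconvex in the field and in the level simultaneously, with all three forms allowed to vary.

The levels need not be equal if they stay bounded. We state this for elliptic curves.

\begin{theorem}\label{thm:main2}
Let $E_1,E_2,E_3$ be elliptic curves over $\Q$, with $E_1$ and $E_2$ semi-stable. For every totally real field $F$ of degree $d\geq 2$ over which the three curves are modular,
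\[
 L(\half,E_1\times E_2\times E_3/F)\ll_{d,E_1,E_2,E_3}D_F^{3/2}(\log D_F)^{9d+1}.
\]
\end{theorem}

The modularity hypothesis holds by base change whenever $F/\Q$ is Galois and solvable. Let $\rho_F$ be the Artin representation with $\zeta_F(s)=\zeta(s)L(s,\rho_F)$. Dividing by the $L$-function over $\Q$ gives a bound in the twist aspect.

\begin{corollary}\label{cor:twists}
In Theorem~\ref{thm:main2}, assume that $L(\half,E_1\times E_2\times E_3)\neq0$. Then
\[
 L(\half,E_1\times E_2\times E_3\times\rho_F)\ll_{d,E_1,E_2,E_3}D_F^{3/2}(\log D_F)^{9d+1}.
\]
In particular, $L(\half,E_1\times E_2\times E_3\times\chi_D)\ll D^{3/2}(\log D)^{19}$ for all fundamental discriminants $D>1$.
\end{corollary}

These $L$-functions have degree $8(d-1)$ over $\Q$, and the bound is the conductor to the power $\frac3{16}+\varepsilon$. This is the exponent that Burgess obtained in degree one.

All of these results follow from a fourth moment bound. Let $B$ be a quaternion algebra over $F$ whose discriminant divides $\fn$ and which is split at no more than one real place. The \emph{newform of $\pi\in\cA(\fn)$ on $B$} is the vector $\phi$ in the Jacquet--Langlands transfer of $\pi$ that is fixed by the adelic units of an Eichler order of reduced discriminant $\fn$, and that has weight two at the split real place if there is one. Norms and integrals refer to the invariant probability measure on $B^\times\A_F^\times\backslash B_\A^\times$, and we normalise $\|\phi\|_2=1$.

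\begin{theorem}\label{thm:main3}
There is an absolute constant $C$ such that $\|\phi\|_4^4\leq C\ell$ for all $F$, $\fn$, $\pi$ and $B$ as above. If $B$ is totally definite, then $\|\phi\|_4^4\leq C\ell/\log\Nm\fq$ for every prime $\fq\mid\fn$.
\end{theorem}

The constant does not even depend on the degree of $F$. Since $\|\phi\|_4\geq1$, the bound is sharp up to the logarithm.

\subsection{Structure of the proof of Theorem~\ref{thm:main3}}
We realise $\pi$ on a Shimura curve $X$, with Hodge bundle $\cL$ of degree $\delta$. The $\pi$-component of the N\'eron--Tate height on $X$ is the height of a metrised line bundle $\cM$ with real coefficients, which we scale to have degree $\delta$ as well. The proof rests on three facts.
\begin{enumerate}
\item The curvature of $\cM$ is the measure $|\phi|^2$. At a real place it lives on $X(\C)$, and at a prime of bad reduction it lives on the edges of the dual graph.
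\item We have $\cM^2=0$, because $\pi$ contributes only one holomorphic differential.
\item We have $\cM\cdot\cL/\delta=\frac{L'}{L}(1,\Ad\pi)+O(\ell)$.
\end{enumerate}
By (1) and the Hodge index theorem, $-(\cM-\cL)^2/\delta$ controls the fourth moment. By (2) it equals $(2\cM\cdot\cL-\cL^2)/\delta$, which is $O(\ell)$ by (3) and a formula of Yuan for $\cL^2$.

To prove (3) we compare the two heights on CM points, and let the CM field tend to infinity while $F$ and $\pi$ stay fixed. The error terms in this comparison depend on $F$ in an uncontrolled way, but they vanish in the limit. This is why the final bound is uniform.

\subsection{Overview of the paper}
Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:bundle} constructs $\cM$ and proves (1) and (2), and Section~\ref{sec:relation} applies the Hodge index theorem. Section~\ref{sec:average} computes the average of central derivatives that is needed for (3). We prove (3) and Theorem~\ref{thm:main3} in Section~\ref{sec:bounds}, and Theorems~\ref{thm:main1} and~\ref{thm:main2} in Section~\ref{sec:triple}. The appendix proves three standard estimates.

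\subsection{Future work}
We use squarefree levels in order to have semi-stable models, and we expect that this restriction can be removed. The restriction to weight two is more serious. In higher weight, the analogue of (2) appears to require the positivity of Beilinson--Bloch heights, which is not known. Our curves are compact, so the method gives no information on $\zeta_F(\half)$.

\subsection{Relation to other work}
Over a fixed field, subconvexity for triple products goes back to Bernstein--Reznikov \cite{BR} in the spectral aspect and to Venkatesh \cite{Ven} in the level aspect. For twists by characters of prime conductor, convexity was broken by Munshi \cite{Mun} for $\mathrm{GL}_3$ and by Sharma \cite{Sha} for $\mathrm{GL}_3\times\mathrm{GL}_2$. Hu and Nelson \cite{HN} treat standard $L$-functions of any degree, twisted by characters of square conductor. We know of no earlier improvement on the exponent $2$ of $D_F$ in Theorems~\ref{thm:main1} and~\ref{thm:main2}, even for real quadratic fields.

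The fourth moment in the level aspect has been studied for $\mathrm{GL}_2$ over $\Q$. For prime level $N$, Blomer \cite{Blo} proved the expected bound $N^\varepsilon$ on average over the form. For individual forms, and in our normalisation, Liu--Masri--Young \cite{LMY} obtained $N^{1/2+\varepsilon}$, and Buttcane--Khan \cite{BK} an exponent slightly below $\frac14$ in large weight. Fischer \cite{Fis} proved the expected bound in the depth aspect.

The measure that an endomorphism of the Jacobian defines on a dual graph is due to Zhang \cite{Zh93} for the identity and to Betts--Dogra \cite{BD} for endomorphisms of trace zero. Ad\v zaga, Derickx and Keller \cite{ADK} express its edge densities, for Hecke correspondences on $X_0(N)^*$, through diagonal entries of Hecke operators on Brandt modules. Proposition~\ref{prop:curvature}(3) is the same description for the projector onto one newform.

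Over $\Q$, Templier \cite{Tem} proved a stronger form of Proposition~\ref{prop:average}, following work of Ricotta--Vidick \cite{RV} on average over the discriminant. He also observed that its main term is a Faltings height. Estimating an off-diagonal sum by absolute values of Hecke eigenvalues is an idea of Holowinsky \cite{Hol}. Finally, Chen, Lu and Zhang conjectured an exact formula of the same shape as (3) for unitary and orthogonal Shimura varieties, and proved it for $\mathrm U(1,1)$ under additional hypotheses; see \cite[\S1.2.3]{Wan}, where a function field analogue is proved. We do not use their result.

\section{Background}\label{sec:background}

Minkowski's bound gives $d=O(\ell)$. The constant in $O(\ell)$ is always absolute. The notations $\ll_\pi$ and $o(\cdot)$ allow any dependence on $F$, $\fn$ and $\pi$. We write $\lambda(\fm)$ for the normalised Hecke eigenvalues of $\pi$, so that $|\lambda(\fp)|\leq2$. A superscript $(\fn)$ removes the Euler factors at $\fn$, and $q$ always denotes $\Nm\fq$.

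\subsection{Adelic line bundles on curves}
We use integrable adelic line bundles with real coefficients \cite{Zh95,YZ17}. They are denoted by calligraphic letters, and the underlying line bundles by roman letters. Let $X$ be a smooth projective connected curve over $F$, not necessarily geometrically connected. At each place $v$, a bundle $\cN$ has a curvature measure $c_1(\cN)_v$ on the analytification of $X$ over $\C_v$. A closed point $y$ defines a probability measure $\mu_{y,v}$ there, and has height $h_\cN(y)=\widehat\deg(\cN|_y)/\deg y$. As $\cN$ and $y$ are defined over $F$, both measures give equal mass to all geometric components. Put $\epsilon_v=1$ for real $v$ and $\epsilon_v=\log\Nm v$ for finite $v$.

If $\deg N=0$, we can write $\cN=\cN_0+\sum_vg_v$. Here $\cN_0$ has curvature zero everywhere, and $g_v$ is a function whose Laplacian is $c_1(\cN)_v$. Its \emph{energy} is $\cD_v=-\int g_v\,c_1(\cN)_v\geq0$. At a real place this equals $\frac1{2\pi}\int|\nabla g_v|^2$. If $v$ is finite and the curvature is supported on the dual graph $\Gamma$ of a semi-stable model, then $g_v$ factors through $\Gamma$ and $\cD_v=\int_\Gamma (g_v')^2$.

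\begin{theorem}[Faltings, Hriljac; see \cite{YZ17}]
For every $\cN'$ of degree zero we have $\cN_0\cdot\cN'=-\langle N,N'\rangle$, where $\langle\ ,\ \rangle$ is the N\'eron--Tate pairing.
\end{theorem}

We use two consequences. The first is
\begin{equation}\label{eq:hodge}
 -\cN^2=\langle N,N\rangle+\sum_v\epsilon_v\cD_v\geq\sum_v\epsilon_v\cD_v .
\end{equation}
The second is that, for any $\cL$ of degree $\delta>0$,
\begin{equation}\label{eq:compare}
 h_\cN(y)-\frac{\cN\cdot\cL}{\delta}=-\Bigl\langle N,\frac y{\deg y}-\frac L\delta\Bigr\rangle+\sum_v\epsilon_v\int g_v\Bigl(\mu_{y,v}-\frac{c_1(\cL)_v}\delta\Bigr).
\end{equation}

\subsection{Shimura curves and the Hodge bundle}
\begin{setup}\label{setup}
Let $\pi\in\cA(\fn)$. Let $\Sigma$ be a set of odd cardinality consisting of all real places of $F$ and some primes dividing $\fn$. Let $X/F$ be the Shimura curve of the incoherent quaternion algebra ramified at $\Sigma$ \cite{YZZ}, of level $U$, the unit group of an Eichler order of reduced discriminant $\fn$. For $v\mid\fn\infty$, let $B(v)$ be the quaternion algebra over $F$ ramified at the symmetric difference of $\Sigma$ and $\{v\}$, and let $\phi_v$ be the newform of $\pi$ on $B(v)$.
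\end{setup}

We keep this setup until the end of Section~\ref{sec:bounds}. The curve $X$ is connected over $F$, and it has no cusps because $d\geq2$. At a real place $\sigma$ it is uniformised by $B(\sigma)$. Let $\cL$ be the pullback to $X$ of the arithmetic Hodge bundle of maximal level \cite[\S4.2]{YZ18}, and let $\delta=\deg L$. At real places, $c_1(\cL)$ is the hyperbolic area divided by $2\pi$.

Let $\cK$ be the set of totally imaginary quadratic extensions $K/F$ in which the primes in $\Sigma$ are inert and the other primes dividing $\fn$ split. We discard the finitely many $K$ for which $\OO_K^\times\neq\OO_F^\times$ or $\Cl_F\to\Cl_K$ is not injective. For $K\in\cK$, let $\fd$ be the relative discriminant and $\eta$ the quadratic character, and put
\[
 G_K:=\Cl_K/\Cl_F,\qquad \kappa(K):=\frac{L'}{L}(1,\eta)+\frac12\log\Nm\fd .
\]
By the class number formula, $\#G_K=c_F\sqrt{\Nm\fd}\,L(1,\eta)$ with $c_F$ independent of $K$. An embedding of $\widehat\OO_K$ in the Eichler order defines a CM point $P_K$, and we let $y_K$ be the closed point of $X$ below it.

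\begin{theorem}[{\cite[Theorem 1.1]{Yua}, \cite[Theorem 1.7]{YZ18}}]
We have
\begin{align*}
 \frac{\cL^2}{2\delta}&=-\frac{\zeta_F'}{\zeta_F}(-1)-\frac d2+\sum_{\fq\in\Sigma}\frac{3q-1}{4(q-1)}\log q,\\
 h_\cL(y_K)&=-\frac{L'}{L}(0,\eta)-\frac12\log\Nm\fd+\frac12\sum_{\fq\in\Sigma}\log q .
\end{align*}
\end{theorem}

The functional equations turn these formulae into
\begin{equation}\label{eq:hodgeheights}
 \cL^2/\delta=O(\ell),\qquad h_\cL(y_K)=\kappa(K)+b_1,
\end{equation}
where $b_1=O(\ell)$ is independent of $K$.

\subsection{Reduction of Shimura curves}\label{subsec:reduction}
Fix a prime $\fq$. Let $U'$ be a sufficiently small normal subgroup of $U$ that agrees with $U$ at $\fq\fn$. Let $X'\to X$ be the corresponding cover, and let $\delta'$ be the degree of $L$ on $X'$. If $\fq\nmid\fn$, then $X'$ has good reduction at $\fq$, and the metric of $\cL$ comes from the smooth model.

\begin{theorem}[Carayol, \v Cerednik--Drinfeld; see \cite{Car,BZ,Raj}]\label{thm:reduction}
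Let $\fq\mid\fn$. Then $X'$ has a regular semi-stable model at $\fq$. The dual graph $\Gamma$ of its geometric special fibre is bipartite, with vertex set $V_0\sqcup V_1$. Its edge set is $E=B(\fq)^\times\backslash\widehat{B(\fq)}{}^\times/U''$, where $U''$ equals $U'$ away from $\fq$ and is the unit group of an order of reduced discriminant $\fq$ at $\fq$. This identification respects $U/U'$ and the Hecke operators away from $\fq$, and these preserve $V_0$ and $V_1$. Moreover:
\begin{enumerate}
\item If $\fq\notin\Sigma$, each connected component of the special fibre consists of two copies of a smooth curve of level prime to $\fq$, crossing at the supersingular points.
\item If $\fq\in\Sigma$, each vertex is a projective line with $q+1$ nodes, and $V_0$ and $V_1$ are copies of the class set of $B(\fq)$ with maximal level at $\fq$.
\end{enumerate}
\end{theorem}

All edges have length one, and we orient them from $V_0$ to $V_1$. As $U'$ is small, the invariant probability measure on $E$ is the uniform one. A \emph{block} is the intersection of $V_0$ or $V_1$ with a connected component of $\Gamma$. The measure $c_1(\cL)_\fq$ is supported on the vertices, and both it and the valency are constant on each block.

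The adjunction formula gives $\delta'=2\delta'/(q+1)+2\#E$ in case (1), and $\delta'=2\#E\,(q-1)/(q+1)$ in case (2). Hence
\begin{equation}\label{eq:edges}
 \tfrac23\leq\delta'/\#E\leq6,
\end{equation}
and the same holds for each connected component.

\subsection{The triple product formula}
Let $\pi_1,\pi_2,\pi_3$ come from Hilbert newforms of parallel weight two and trivial character, of any levels, and let $\Pi=\pi_1\times\pi_2\times\pi_3$.

\begin{theorem}[Harris--Kudla \cite{HK}, Prasad \cite{Pra}, Ichino \cite{Ich}]\label{thm:ichino}
Suppose that $L(\half,\Pi)\neq0$. Then there is a unique quaternion algebra $B$ to which all $\pi_i$ transfer and on which the trilinear period is non-zero. It is totally definite. For factorisable unit vectors $\phi_i$ in the transfers,
\[
 \Bigl|\int\phi_1\phi_2\phi_3\Bigr|^2=\frac{c_d\,\zeta_F(2)^2}{m_B}\cdot\frac{L(\half,\Pi)}{\prod_iL(1,\Ad\pi_i)}\prod_{\fq}I_\fq .
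\]
Here $c_d>0$ depends only on $d$, the Eichler mass is $m_B=2^{1-d}|\zeta_F(-1)|\prod_{\fq\mid\operatorname{disc}B}(q-1)$, and
\[
 I_\fq=\frac{\prod_iL_\fq(1,\Ad\pi_i)}{\zeta_\fq(2)^2L_\fq(\half,\Pi)}\int_{B_\fq^\times/F_\fq^\times}\prod_i\langle g\phi_{i,\fq},\phi_{i,\fq}\rangle\,dg ,
\]
where the image of the units of a maximal order has volume one. For unramified data, $I_\fq=1$.
\end{theorem}

The exponent $\frac32$ in our theorems comes from $|\zeta_F(-1)|\ll_dD_F^{3/2}$.

\section{The line bundle of a newform has self-intersection zero}\label{sec:bundle}

Let $A/F$ be the simple abelian variety attached to $\pi$ \cite[Chapter 3]{YZZ}, and let $n=\dim A$. Then $k=\End(A)\otimes\Q$ is a totally real field of degree $n$, and $\pi$ corresponds to an embedding $\iota\colon k\to\R$. There is a non-constant morphism $f\colon X\to A$ that sends the Hodge class of each geometric component to a torsion point. Up to torsion, it intertwines each Hecke operator $T_\fp$ with an element $a_\fp\in k$, and $\iota(a_\fp)=\lambda(\fp)\sqrt{\Nm\fp}$.

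Fix a symmetric ample line bundle $H$ on $A$. The Rosati involution is trivial on $k$. Composing the polarisation with $t\in k$ therefore gives a symmetric class $H_t$, which is ample when $t$ is totally positive. Let $\cH_t$ be $H_t$ with its canonical adelic metric, and extend the map $t\mapsto\cH_t$ linearly to $k\otimes\R$. Let $t_\pi\in k\otimes\R$ be the idempotent belonging to $\iota$.

At a real place, $A$ has a basis of holomorphic differentials $\alpha_\tau$, indexed by the embeddings $\tau$ of $k$, in which $k$ acts diagonally. After scaling, $c_1(\cH_t)=\sum_\tau\tau(t)\,i\alpha_\tau\wedge\overline{\alpha_\tau}$. In particular,
\begin{equation}\label{eq:rankone}
 c_1(\cH_{t_\pi})=i\alpha_\iota\wedge\overline{\alpha_\iota},\qquad\text{so}\qquad c_1(\cH_{t_\pi})^2=0 .
\end{equation}

\begin{definition}
The \emph{line bundle of $\pi$} is the positive multiple $\cM$ of $f^*\cH_{t_\pi}$ that has degree $\delta$.
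\end{definition}

\begin{proposition}\label{prop:zero}
We have $\cM^2=0$.
\end{proposition}

\begin{proof}
Let $Z=f(X)$. By the projection formula, it suffices to show that $\cH_{t_\pi}^2\cdot Z=0$. After replacing $H$ by a multiple, we can find sections $s_1,\dots,s_{n-1}$ of $H$ whose common zero locus is a curve containing $Z$. Scale the canonical metric $\cH$ by constants at finitely many places so that $\|s_i\|\leq1$ everywhere. This gives a nef bundle $\cH'=\cH+c$, with a constant $c\geq0$.

Let $t\in k$ be totally positive, so that $\cH_t$ is nef. Nef bundles have non-negative intersection numbers on all subvarieties. We apply the induction formula for intersection numbers to $s_1,\dots,s_{n-1}$ in turn, and drop the integrals of $-\log\|s_i\|$ and the components that do not contain $Z$. This gives
\[
 0\leq\cH_t^2\cdot Z\leq\cH_t^2\cdot(\cH')^{n-1}=\cH_t^2\cdot\cH^{n-1}+(n-1)\,c\,(H_t^2\cdot H^{n-2}),
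\]
where the last term is absent if $n=1$. The first term on the right vanishes: pullback by $[2]$ multiplies it by $4^{n+1}$, and also by $\deg[2]=4^n$. Now let $t$ tend to $t_\pi$. The second term tends to zero by \eqref{eq:rankone}.
\end{proof}

\begin{proposition}\label{prop:curvature}
The curvature of $\cM$ is as follows.
\begin{enumerate}
\item At a real place $\sigma$, it is $|\phi_\sigma|^2c_1(\cL)_\sigma$.
\item At a prime $\fq\nmid\fn$, it is $c_1(\cL)_\fq$.
\item At a prime $\fq\mid\fn$, its pullback to $X'$ is the measure $\frac{\delta'}{\#E}\sum_{e\in E}|\phi_\fq(e)|^2\,dx_e$ on $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case both measures have the same total mass, so we only need proportionality.

(1) The differential $f^*\alpha_\iota$ has level $U$ and the Hecke eigenvalues of $\pi$. By multiplicity one it is a multiple of the newform, and the claim follows from \eqref{eq:rankone}.

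(2) The map $f$ extends from the smooth model of $X'$ to the abelian scheme extending $A$, and the canonical metrics come from that abelian scheme. So both measures are supported at the generic points of the special fibre, and both give these points equal masses.

(3) As $\pi_\fq$ is an unramified twist of the Steinberg representation, $A$ has toric reduction. Over $\C_\fq$ it is the quotient of a torus $T$ by a lattice, and $X^*(T)\otimes\Q$ has dimension one over $k$. Let $\trop\colon T\to\operatorname{Hom}(X^*(T),\R)$ be the valuation map. The pullback of $H_t$ to $T$ is trivial. Up to an affine function of $\trop$, its canonical metric is given by $\frac12\beta(t\trop,\trop)$, where $\beta$ is a positive definite form for which $k$ is self-adjoint. For $t=t_\pi$ this function is $(u\circ\trop)^2$, with $u$ in the $\iota$-eigenspace of $X^*(T)\otimes\R$.

Locally on the analytification of $X'$, the map $f$ lifts to $T$. The function $w=u\circ\trop\circ f$ is then well defined up to a constant, and is a real combination of valuations of invertible analytic functions. So it is harmonic: it is locally constant off $\Gamma$, it has a constant slope $a(e)$ on each edge $e$, and its outgoing slopes at each vertex sum to zero. The Laplacian of $w^2$ is therefore $2\sum_ea(e)^2dx_e$, with no mass at the vertices.

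The function $a$ on $E$ is $U$-invariant, because $f$ is defined on $X$. Since $f$ intertwines $T_\fp$ with $a_\fp$, we have $T_\fp a=\iota(a_\fp)a$ for almost all $\fp$. By multiplicity one, $a$ is a multiple of $\phi_\fq$.
\end{proof}

\section{The relation between fourth moments and intersection numbers}\label{sec:relation}

From now on, $\cN:=\cM-\cL$, and $g_v$ and $\cD_v$ are its potentials and energies. By Proposition~\ref{prop:curvature}(2) we may take $g_v=0$ for $v\nmid\fn\infty$. Expanding $(\cN+\cL)^2=0$ gives
\begin{equation}\label{eq:theta}
 \Theta:=-\frac{\cN^2}\delta=\frac{2\,\cN\cdot\cL}\delta+\frac{\cL^2}\delta .
\end{equation}
The next proposition reduces Theorem~\ref{thm:main3} to a bound for $\Theta$.

\begin{proposition}\label{prop:relation}
For every prime $\fq\mid\fn$ we have $\|\phi_\fq\|_4^4\log q\leq18\,\Theta$. For every real place $\sigma$ we have $\|\phi_\sigma\|_4^4\ll1+\Theta$, with an absolute constant.
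\end{proposition}

\begin{proof}
By \eqref{eq:hodge}, $\epsilon_v\cD_v/\delta\leq\Theta$ for each place $v$.

Let $\fq\mid\fn$. Pullback to $X'$ multiplies $\cD_\fq$ and $\delta$ by the same factor. On an edge $e$, the derivative $g_\fq'$ is affine with slope $m_e=\delta'|\phi_\fq(e)|^2/\#E$, so the integral of its square is at least $m_e^2/12$. By \eqref{eq:edges},
\[
 \frac{\cD_\fq}\delta\geq\frac1{12\,\delta'}\sum_{e\in E}m_e^2=\frac{\delta'}{12\,\#E}\|\phi_\fq\|_4^4\geq\frac1{18}\|\phi_\fq\|_4^4 .
\]

Let $\sigma$ be real, and put $\varrho=|\phi_\sigma|^2$. Let $(u_j)$ be an orthonormal basis of Laplace eigenfunctions on $X_\sigma(\C)$ for the hyperbolic probability measure, with eigenvalues $\nu_j\geq 0$. The function $\varrho-1$ has mean zero on each component, and it is the hyperbolic Laplacian of $g_\sigma$. Hence
\[
 \frac{\cD_\sigma}\delta=\sum_{\nu_j>0}\frac{|\langle\varrho,u_j\rangle|^2}{\nu_j}.
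\]
Fix, once and for all, a smooth non-negative radial kernel $\omega$ on the hyperbolic plane with compact support and integral one. In the disc model centred at any point, $\varrho=(1-|z|^2)^2|h(z)|^2$ with $h$ holomorphic. The mean value inequality for $|h|^2$ gives $\varrho\ll\omega*\varrho$ pointwise. Convolution with $\omega$ multiplies $u_j$ by a number of size $O(\min(1,1/\nu_j))$, as one sees by applying the Laplacian to $\omega$. Therefore
\[
 \|\phi_\sigma\|_4^4=\|\varrho\|_2^2\ll\|\omega*\varrho\|_2^2\ll1+\cD_\sigma/\delta .
\]
The constants depend only on $\omega$, since the argument takes place on the hyperbolic plane.
\end{proof}

\section{Averaging central derivatives over class groups}\label{sec:average}

For $K\in\cK$ and a character $\chi$ of $G_K$, the Rankin--Selberg $L$-function is
\[
 L(s,\pi_K\otimes\chi)=L^{(\fn)}(2s,\eta)\sum_{\fa\subseteq\OO_K}\chi(\fa)\lambda(\Nm_{K/F}\fa)\,\Nm\fa^{-s}.
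\]
Its completion is obtained by multiplying by $Q^s\Gamma_\C(s+\half)^{2d}$, where $Q=D_F^2\Nm(\fn\fd)$, and its sign is $(-1)^{\#\Sigma}=-1$. In this section we evaluate
\[
 W(K):=\frac1{\#G_K}\sum_\chi L'(\half,\pi_K\otimes\chi)
\]
along one sequence of fields, which is all that we need.

\begin{proposition}\label{prop:average}
There are constants $c>0$ and $b_2=O(\ell)$, and a sequence of fields $K\in\cK$ with $\Nm\fd\to\infty$, along which
\[
 W(K)=c\,L(1,\eta)\Bigl(\kappa(K)+\frac{L'}L(1,\Ad\pi)+b_2+o(1)\Bigr).
\]
\end{proposition}

We call an integral ideal of $K$ \emph{off-diagonal} if it is trivial in $G_K$ but is not extended from $F$.

\begin{lemma}\label{lem:count}
Let $\fm$ be an ideal of $\OO_F$. The number of pairs $(K,\fa)$, where $K\in\cK$ and $\fa$ is off-diagonal with $\Nm_{K/F}\fa=\fm$, is $\ll_F\sqrt{\Nm\fm}$. Every such pair satisfies $\Nm\fd\ll_F\Nm\fm$.
\end{lemma}

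\begin{proof}
Fix integral representatives of $\Cl_F$. For one of them, say $\fb$, we have $\fa\fb=\alpha\OO_K$ with $\alpha\in\OO_K\setminus F$. The relative norm $m$ of $\alpha$ is a totally positive generator of $\fm\fb^2$. Modulo squares of units, this ideal has at most $2^d$ generators, and each has a representative whose conjugates are all $\ll_F\Nm\fm^{1/d}$. Multiplying $\alpha$ by a unit of $F$, we may assume that $m$ is one of these representatives.

The trace $t\in\OO_F$ of $\alpha$ satisfies $t^2<4m$ at every real place, so there are $\ll_F\sqrt{\Nm\fm}$ choices for it. The pair $(t,m)$ determines $K$, and it determines $\alpha$ up to conjugation. Finally, $\fd$ divides $t^2-4m$, which is non-zero and has norm $\ll_F\Nm\fm$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:average}]
Put $\gamma(u)=((2\pi)^{-u}\Gamma(1+u))^{2d}$. The approximate functional equation and orthogonality of characters give
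\[
 W(K)=2\sum_{[\fa]=1\text{ in }G_K}\frac{\lambda(\Nm_{K/F}\fa)}{\sqrt{\Nm\fa}}\,V\Bigl(\frac{\Nm\fa}Q\Bigr),\qquad
 V(x)=\frac1{2\pi i}\int_{(2)}L^{(\fn)}(1+2u,\eta)\gamma(u)x^{-u}\frac{du}{u^2}.
\]
We have $V(x)\ll_Fx^{-2}$ uniformly in $K$. Write $W(K)=W_0(K)+W_1(K)$, where $W_0$ is the contribution of the ideals extended from $F$.

\emph{The diagonal term.} Let $S(s)=\sum_\fb\lambda(\fb^2)\Nm\fb^{-s}=L(s,\Ad\pi)/\zeta_F^{(\fn)}(2s)$. Then
\[
 W_0(K)=\frac2{2\pi i}\int_{(2)}L^{(\fn)}(1+2u,\eta)\,S(1+2u)\,\gamma(u)\,Q^u\,\frac{du}{u^2}.
\]
We move the contour to $\operatorname{Re}u=-\frac14$. As $\zeta_F$ has no zeros of real part at least one, the only pole is at $u=0$. By subconvexity for $L(s,\eta)$ over the fixed field $F$ \cite{MV}, the new integral is $\ll_\pi\Nm\fd^{-\theta}$ for some $\theta>0$. This is $o(L(1,\eta))$ by Siegel's theorem. The pole contributes
\[
 4L^{(\fn)}(1,\eta)\,S(1)\Bigl(\kappa(K)+\frac{L'}L(1,\Ad\pi)+b_2\Bigr),
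\]
where
\[
 b_2=\log D_F+\frac12\log\Nm\fn+\sum_{\fq\mid\fn}\frac{\eta(\fq)\log q}{q-\eta(\fq)}-2\,\frac{(\zeta_F^{(\fn)})'}{\zeta_F^{(\fn)}}(2)+\frac{\gamma'(0)}2=O(\ell).
\]
For $\fq\mid\fn$, the value $\eta(\fq)$ is the same for all $K\in\cK$. So neither $b_2$ nor $L^{(\fn)}(1,\eta)/L(1,\eta)$ depends on $K$.

\emph{The off-diagonal term.} Let $\cK(Y)$ be the set of $K\in\cK$ with $Y<\Nm\fd\leq2Y$. Lemmas~\ref{lem:count} and~\ref{lem:absolute} give
\[
 \sum_{K\in\cK(Y)}|W_1(K)|\ll_\pi\sum_{\Nm\fm\gg_FY}|\lambda(\fm)|\Bigl(\frac Y{\Nm\fm}\Bigr)^2=o(Y).
\]
On the other hand, Datskovsky \cite{Dat} proved the following mean value theorem. The sum of the class number times the regulator, over the quadratic extensions of $F$ with $\Nm\fd\leq Y$ and with prescribed completions at finitely many places, is asymptotic to a positive multiple of $Y^{3/2}$. By the class number formula, this implies $\sum_{K\in\cK(Y)}L(1,\eta)\gg_\pi Y$. For each large $Y$ we choose the field in $\cK(Y)$ that minimises $|W_1(K)|/L(1,\eta)$. Along these fields, $W_1(K)=o(L(1,\eta))$.
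\end{proof}

\section{Bounds on the intersection number and the fourth moment}\label{sec:bounds}

\subsection{Comparing the two heights on CM points}
For a function $g$ on the vertices of $\Gamma$, let $g^\flat$ be obtained by averaging $g$ over each block. We need the following standard form of the equidistribution of CM points; compare \cite{Zh05}.

\begin{lemma}\label{lem:equi}
Let $\Nm\fd\to\infty$ with $K\in\cK$, and write $y=y_K$.
\begin{enumerate}
\item The N\'eron--Tate height of $y/\deg y-L/\delta$ tends to zero.
\item At each real place $\sigma$, the measure $\mu_{y,\sigma}$ tends weakly to $c_1(\cL)_\sigma/\delta$.
\item For $\fq\mid\fn$, the points of $X'$ above $y$ reduce to vertices of $\Gamma$. For any fixed $U$-invariant function $g$ on the vertices, the mean of $g-g^\flat$ over these points tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\fq\notin\Sigma$, then $\fq$ splits in $K$ and the points have ordinary reduction. Each block is a single vertex, so $g=g^\flat$ and (3) holds. If $\fq\in\Sigma$, then $K_\fq/F_\fq$ is unramified, so the fixed points of $K^\times$ in Drinfeld's upper half plane lie over a vertex. The reduction of $y$ then consists of $\widehat K^\times$-orbits in the class sets $V_i/U$. By strong approximation the blocks are the fibres of the reduced norm, so $g-g^\flat$ is a sum of cusp forms on $B(\fq)$.

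In (2), the two measures agree on locally constant functions, so it suffices to test them against cusp forms on $B(\sigma)$. In (1), it suffices to consider the image of the divisor in each simple quotient of the Jacobian.

In all cases we must therefore bound the mean, over a full $\widehat K^\times$-orbit, of a fixed vector in a fixed cuspidal representation $\tau$ that is unramified outside $\fn$. This mean vanishes unless $\tau$ has trivial central character. At the places dividing $\fn\infty$, the local data range over a finite set. The Waldspurger and Gross--Zagier formulae \cite[\S1]{CST} then bound the square of the mean, respectively its height, by a constant times
\[
 \frac{|L(\half,\tau_K)|+|L'(\half,\tau_K)|}{\sqrt{\Nm\fd}\;L(1,\eta)^2}.
\]
This tends to zero by subconvexity for $L(s,\tau\otimes\eta)$ over the fixed field $F$ \cite{MV} and Siegel's theorem.
\end{proof}

\begin{lemma}\label{lem:compare}
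As $\Nm\fd\to\infty$ with $K\in\cK$, we have $|h_\cN(y_K)-\cN\cdot\cL/\delta|\leq6\log\Nm\fn+o(1)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:compare}. The N\'eron--Tate term and the terms at the real places tend to zero by Lemma~\ref{lem:equi}. It remains to show that the integral at a prime $\fq\mid\fn$ has absolute value at most $6+o(1)$.

We compute it on $X'$ and write $g=g_\fq$. By Lemma~\ref{lem:equi}(3), and because $c_1(\cL)_\fq$ is constant on blocks, replacing $g$ by $g^\flat$ changes the integral by $o(1)$. The two probability measures give the same mass to each connected component $\Gamma^0$ of $\Gamma$. So it suffices to show that the two values of $g^\flat$ on $\Gamma^0$ differ by at most $6$.

Let $E^0$ be the edge set of $\Gamma^0$, and let $\delta^0$ be the degree of $L$ on the corresponding geometric component. Let $s$ be the function that is $0$ on $V_0$, is $1$ on $V_1$ and is affine on edges. Since the valency is constant on blocks, the difference in question is
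\[
 \frac1{\#E^0}\int_{\Gamma^0}g's'=-\frac1{\#E^0}\int_{\Gamma^0}s\,\bigl(c_1(\cM)_\fq-c_1(\cL)_\fq\bigr).
\]
Both curvatures are positive measures of mass $\delta^0$, and $0\leq s\leq1$. The absolute value is thus at most $\delta^0/\#E^0\leq6$.
\end{proof}

\subsection{The intersection number}
\begin{theorem}\label{thm:theta}
We have $\Theta=2\frac{L'}L(1,\Ad\pi)+O(\ell)$. In particular, $\Theta=O(\ell)$.
\end{theorem}

\begin{proof}
Let $\hat h$ be the N\'eron--Tate height of $H_{t_\pi}$, extended to a Hermitian form on $A(\overline F)\otimes\C$. As $\pi$ has trivial central character, $\Cl_K$ acts on $f(P_K)\otimes1$ through $G_K$. The explicit Gross--Zagier formula \cite[Theorem 1.5]{CST}, which is based on \cite{YZZ}, states that
\[
 \hat h\Bigl(\sum_{t\in G_K}\chi(t)f(P_K)^t\Bigr)=c'\sqrt{\Nm\fd}\;L'(\half,\pi_K\otimes\chi).
\]
The constant $c'>0$ is independent of $\chi$ and of $K\in\cK$, because $\fd$ is prime to $\fn$ and we discarded the fields with extra units or with capitulation. Summing over $\chi$ gives
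\[
 \#G_K\cdot\hat h(f(P_K))=c'\sqrt{\Nm\fd}\;W(K).
\]
So $h_\cM(y_K)$ is a constant multiple of $W(K)/L(1,\eta)$. Along the sequence of Proposition~\ref{prop:average}, we obtain
\[
 h_\cM(y_K)=c''\Bigl(\kappa(K)+\frac{L'}L(1,\Ad\pi)+b_2+o(1)\Bigr)
\]
for some constant $c''$.

Now $h_\cL(y_K)=\kappa(K)+b_1$ by \eqref{eq:hodgeheights}. The difference $h_\cN=h_\cM-h_\cL$ stays bounded by Lemma~\ref{lem:compare}, while $\kappa(K)\to\infty$ by Lemma~\ref{lem:colmez}. This forces $c''=1$. Hence $h_\cN(y_K)$ converges to $\frac{L'}L(1,\Ad\pi)+b_2-b_1$, and Lemma~\ref{lem:compare} gives
\[
 \Bigl|\frac{\cN\cdot\cL}\delta-\frac{L'}L(1,\Ad\pi)\Bigr|\leq|b_1|+|b_2|+6\log\Nm\fn=O(\ell).
\]
The first assertion now follows from \eqref{eq:theta} and \eqref{eq:hodgeheights}, and the second from Lemma~\ref{lem:adjoint}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
If $B$ is split at a real place, let $v$ be that place. Otherwise let $v$ be any prime $\fq\mid\fn$. Let $\Sigma$ be the symmetric difference of $\{v\}$ and the ramification set of $B$. Then we are in Setup~\ref{setup}, with $B=B(v)$. Proposition~\ref{prop:relation} and Theorem~\ref{thm:theta} give the result.
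\end{proof}

\section{Subconvexity for triple product $L$-functions}\label{sec:triple}

The adjoint $L$-function of a Hilbert newform $\pi$ of parallel weight two and any level $\fm$ is entire and satisfies the Ramanujan bound. By convexity it therefore satisfies the standard estimate
\begin{equation}\label{eq:adone}
 L(1,\Ad\pi)\ll_d\bigl(\log(D_F\Nm\fm)\bigr)^{3d}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $\pi_3$ be such that $L(\half,\Pi)\neq0$. Let $B$ be as in Theorem~\ref{thm:ichino}, and let $\phi_i$ be the newforms on $B$ for a common Eichler order. We compute $I_\fq$ for $\fq\mid\fn$. The component $\pi_{i,\fq}$ is the Steinberg representation twisted by an unramified character, which takes a value $w_i=\pm1$ on uniformisers. With $w=w_1w_2w_3$, we have
\[
 L_\fq(1,\Ad\pi_i)=\zeta_\fq(2),\qquad L_\fq(\half,\Pi)^{-1}=(1-wq^{-2})(1-wq^{-1})^2 .
\]
By \cite{Pra}, $B$ is ramified at $\fq$ if and only if $w=1$.

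If $w=1$, the integrand is $1$ on a group of volume $2$, so $I_\fq=2(q-1)^2/q^2$.

If $w=-1$, we sum over the Iwahori double cosets in $\mathrm{PGL}_2(F_\fq)$. There are two of length $0$, and four of each length $j\geq1$. A coset of length $j$ has volume $q^j/(q+1)$, and the product of the three matrix coefficients on it is $(-q)^{-3j}$. The integral is therefore
\[
 \frac2{q+1}\Bigl(1+2\sum_{j\geq1}(-q^{-2})^j\Bigr)=\frac{2(q-1)}{q^2+1},
\]
which gives $I_\fq=2(q+1)/q^2$.

Theorem~\ref{thm:ichino} and \eqref{eq:adone} now show that $L(\half,\Pi)>0$ and that
\[
 L(\half,\Pi)\ll_dD_F^{3/2}\,\ell^{9d}\prod_{\fq\mid\fn}\frac{q^2}{2(q-1)}\cdot\Bigl|\int\phi_1\phi_2\phi_3\Bigr|^2 .
\]
For a fixed $B$, the forms $\phi_3$ are orthonormal. By Bessel's inequality and Theorem~\ref{thm:main3},
\[
 \sum_{\phi_3}\Bigl|\int\phi_1\phi_2\phi_3\Bigr|^2\leq\|\phi_1\phi_2\|_2^2\leq\|\phi_1\|_4^2\|\phi_2\|_4^2\leq C\ell .
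\]
There are at most $\prod_{\fq\mid\fn}2$ algebras $B$, and $\prod_{\fq\mid\fn}q/(q-1)\ll_d\ell$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
All constants in this proof may depend on $d$ and on the three curves. Let $\pi_i$ correspond to $E_i/F$, and let $\fn_i$ be its level. The norms $\Nm\fn_i$ are bounded. Since $E_1$ and $E_2$ are semi-stable and have bad reduction somewhere, $\fn_1$ and $\fn_2$ are squarefree and different from $(1)$. We may assume that $L(\half,\Pi)\neq0$. The discriminant of the algebra $B$ of Theorem~\ref{thm:ichino} then divides both $\fn_1$ and $\fn_2$.

Let $\fq\mid\fn_1\fn_2\fn_3$. The field $F_\fq$ has degree at most $d$ over one of finitely many fields $\Q_p$. Hence there are only finitely many possibilities for $F_\fq$, $B_\fq$ and the three local representations. For each possibility that occurs, we fix unit vectors with $I_\fq\neq0$; these exist because the global period is non-zero. At all other primes we take spherical vectors. The resulting forms $\phi_i$ satisfy $\prod_\fq|I_\fq|\gg1$.

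By irreducibility, each of the fixed local vectors is a finite linear combination of translates of the new vector. So $\phi_1$ and $\phi_2$ are combinations of boundedly many translates of newforms, with bounded coefficients. Translation preserves the $L^4$-norm, so Theorem~\ref{thm:main3} gives $\|\phi_i\|_4^4\ll\log D_F$ for $i=1,2$. By H\"older's inequality, $|\int\phi_1\phi_2\phi_3|^2\ll\log D_F$. We conclude by Theorem~\ref{thm:ichino} and \eqref{eq:adone}.
\end{proof}

\begin{example}
Let $E_1=E_2=E_3$ have conductor $11$. The definite quaternion algebra over $\Q$ of discriminant $11$ has two ideal classes, of measures $\frac35$ and $\frac25$. The newform is proportional to the function with values $2$ and $-3$, whose cube has integral $-6$. By \cite{GK}, the hypothesis of Corollary~\ref{cor:twists} holds. For all fundamental discriminants $D>1$ we obtain
\[
 L(\half,\Sym^3E_1\times\chi_D)\,L(\half,E_1\times\chi_D)^2\ll D^{3/2}(\log D)^{19}.
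\]
\end{example}

\appendix
\section{Three standard estimates}

The first lemma is the argument of Goldfeld, Hoffstein and Lieman \cite{GHL}. We repeat it because we need an absolute constant.

\begin{lemma}\label{lem:adjoint}
For $\pi\in\cA(\fn)$ we have $\frac{L'}L(1,\Ad\pi)=O(\ell)$.
\end{lemma}

\begin{proof}
As $\pi$ has a Steinberg component, $\Ad\pi$ and $\Sym^4\pi$ are cuspidal \cite{Kim,KS}. Let $Z$ be $\zeta_F$ or one of their $L$-functions, and let $r$ be its order of pole at $1$. The Hadamard factorisation gives, for real $1<s\leq2$,
\begin{equation}\label{eq:hadamard}
 \frac{Z'}Z(s)=\sum_\rho\operatorname{Re}\frac1{s-\rho}-\frac r{s-1}+O(\ell),
\end{equation}
where $\rho$ runs over the non-trivial zeros. The logarithm of $\zeta_F(s)^2L(s,\Ad\pi)^3L(s,\Sym^4\pi)$ has non-negative coefficients. Hence the zeros of $L(s,\Ad\pi)$ satisfy
\[
 3\sum_\rho\operatorname{Re}\frac1{1+x-\rho}\leq\frac2x+C_0\ell\qquad(0<x\leq1)
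\]
for an absolute constant $C_0\geq1$. For $x=1/(2C_0\ell)$, the sum is at most $5/(6x)$. A zero with $|1-\rho|\leq x/20$ would contribute at least $400/(441x)$, so there is none. Therefore $|1+x-\rho|\leq21|1-\rho|$, and $0\leq\operatorname{Re}\frac1{1-\rho}\leq441\operatorname{Re}\frac1{1+x-\rho}$ for all $\rho$. Now let $s\to1$ in \eqref{eq:hadamard}.
\end{proof}

The next lemma follows Elliott, Moreno and Shahidi \cite{EMS}.

\begin{lemma}\label{lem:absolute}
For $\pi\in\cA(\fn)$ we have $\sum_{\Nm\fm\leq Y}|\lambda(\fm)|\ll_\pi Y(\log Y)^{-1/18}$.
\end{lemma}

\begin{proof}
For $|x|\leq2$ we have $|x|\leq1+\frac12(x^2-1)-\frac1{18}(x^2-1)^2$. The numbers $\lambda(\fp)^2-1$ are the Hecke eigenvalues of the cuspidal representation $\Ad\pi$. By Rankin--Selberg theory,
\[
 \sum_{\Nm\fp\leq Y}\frac{|\lambda(\fp)|}{\Nm\fp}\leq\frac{17}{18}\log\log Y+O_\pi(1).
\]
The multiplicative function $a(m)=\sum_{\Nm\fm=m}|\lambda(\fm)|$ is bounded by a divisor function. So $\sum_{m\leq Y}a(m)\ll_d\frac Y{\log Y}\exp\bigl(\sum_{p\leq Y}a(p)/p\bigr)$ by \cite[Theorem 01]{HT}, and the lemma follows.
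\end{proof}

The last lemma is due to Colmez \cite{Col}.

\begin{lemma}\label{lem:colmez}
For fixed $F$, we have $\kappa(K)\to\infty$ as $\Nm\fd\to\infty$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the completion of $L(s,\eta)$, including the conductor. For real $s\geq 1$ we have $\frac{\Lambda'}\Lambda(s)=\sum_\rho\operatorname{Re}\frac1{s-\rho}$. Pairing $\rho$ with $1-\bar\rho$ gives
\[
 \frac{\Lambda'}\Lambda(1)\geq\frac12\sum_\rho\frac1{1+(\operatorname{Im}\rho)^2}\geq\frac14\,\frac{\Lambda'}\Lambda(2).
\]
The left side is $\kappa(K)+O_F(1)$, and the right side is $\frac18\log\Nm\fd+O_F(1)$.
\end{proof}

\begin{thebibliography}{YZZ13}
\bibitem[ADK26]{ADK} N. Ad\v zaga, M. Derickx and T. Keller, \emph{Semi-stable models, local heights and quadratic Chabauty for $X_0(N)^*$}, preprint, 2026.
\bibitem[BR10]{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).
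\bibitem[BD19]{BD} L. A. Betts and N. Dogra, \emph{The local theory of unipotent Kummer maps and refined Selmer schemes}, arXiv:1909.05734.
\bibitem[Blo13]{Blo} V. Blomer, \emph{On the 4-norm of an automorphic form}, J. Eur. Math. Soc. 15 (2013).
\bibitem[BZ95]{BZ} J.-F. Boutot and T. Zink, \emph{The $p$-adic uniformization of Shimura curves}, preprint, 1995.
\bibitem[BK15]{BK} J. Buttcane and R. Khan, \emph{$L^4$-norms of Hecke newforms of large level}, Math. Ann. 362 (2015).
\bibitem[CST14]{CST} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).
\bibitem[Car86]{Car} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).
\bibitem[Col98]{Col} P. Colmez, \emph{Sur la hauteur de Faltings des vari\'et\'es ab\'eliennes \`a multiplication complexe}, Compositio Math. 111 (1998).
\bibitem[Dat93]{Dat} B. Datskovsky, \emph{A mean-value theorem for class numbers of quadratic extensions}, Contemp. Math. 143 (1993).
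\bibitem[EMS84]{EMS} P. Elliott, C. Moreno and F. Shahidi, \emph{On the absolute value of Ramanujan's $\tau$-function}, Math. Ann. 266 (1984).
\bibitem[Fis26]{Fis} M. Fischer, \emph{$L^4$-norms of automorphic forms in the depth aspect}, arXiv:2602.19646.
\bibitem[GHL94]{GHL} D. Goldfeld, J. Hoffstein and D. Lieman, \emph{An effective zero-free region}, Ann. of Math. 140 (1994).
\bibitem[GK92]{GK} B. Gross and S. Kudla, \emph{Heights and the central critical values of triple product $L$-functions}, Compositio Math. 81 (1992).
\bibitem[HT88]{HT} R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.
\bibitem[HK04]{HK} M. Harris and S. Kudla, \emph{On a conjecture of Jacquet}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins University Press, 2004.
\bibitem[Hol09]{Hol} R. Holowinsky, \emph{A sieve method for shifted convolution sums}, Duke Math. J. 146 (2009).
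\bibitem[HN25]{HN} Y. Hu and P. Nelson, \emph{The subconvexity bound for standard $L$-function in level aspect}, arXiv:2503.12310.
\bibitem[Ich08]{Ich} A. Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. 145 (2008).
\bibitem[Kim03]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[KS02]{KS} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002).
\bibitem[LMY13]{LMY} S.-C. Liu, R. Masri and M. Young, \emph{Subconvexity and equidistribution of Heegner points in the level aspect}, Compos. Math. 149 (2013).
\bibitem[MV10]{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Mun15]{Mun} R. Munshi, \emph{The circle method and bounds for $L$-functions IV}, Ann. of Math. 182 (2015).
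\bibitem[Pra90]{Pra} D. Prasad, \emph{Trilinear forms for representations of $\mathrm{GL}(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).
\bibitem[Raj01]{Raj} A. Rajaei, \emph{On the levels of mod $\ell$ Hilbert modular forms}, J. Reine Angew. Math. 537 (2001).
\bibitem[RV08]{RV} G. Ricotta and T. Vidick, \emph{Hauteur asymptotique des points de Heegner}, Canad. J. Math. 60 (2008).
\bibitem[Sha19]{Sha} P. Sharma, \emph{Subconvexity for $GL(3)\times GL(2)$ twists}, with an appendix by W. Sawin, arXiv:1906.09493.
\bibitem[Tem11]{Tem} N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157 (2011).
\bibitem[Ven10]{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem[Wan26]{Wan} Z. Wang, \emph{Diagonal cycles on Shtukas and the adjoint $L$-function}, arXiv:2607.25237.
\bibitem[Yua22]{Yua} X. Yuan, \emph{Modular heights of quaternionic Shimura curves}, arXiv:2205.13995.
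\bibitem[YZ17]{YZ17} X. Yuan and S. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).
\bibitem[YZ18]{YZ18} X. Yuan and S. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).
\bibitem[YZZ13]{YZZ} X. Yuan, S. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, 2013.
\bibitem[Zha93]{Zh93} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).
\bibitem[Zha95]{Zh95} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\bibitem[Zha05]{Zh05} S. Zhang, \emph{Equidistribution of CM-points on quaternion Shimura varieties}, Int. Math. Res. Not. 2005.
\end{thebibliography}

\end{document}
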